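\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand\eps{\varepsilon}
\newcommand\R{\mathbb R}
\newcommand\HH{\mathbb H}
\newcommand\E{\mathbb E}
\newcommand\Prb{\mathbb P}
\newcommand\one{\mathbf 1}
\newcommand\cB{\mathcal B}
\newcommand\cE{\mathcal E}
\newcommand\cG{\mathcal G}
\newcommand\cT{\mathcal T}

\title{Counting graphic sequences exactly, and by number of edges}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G(n)$ be the number of degree sequences of simple graphs on $n$ vertices. Balister, Donderwinkel, Groenland, Johnston and Scott proved that $G(n)=(c+o(1))4^n/n^{3/4}$. We determine $G(n)$ exactly, by an explicit formula for its generating function, and deduce a complete asymptotic expansion.

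We also find the asymptotic proportion of sequences that are graphic when the number of edges is prescribed, over the whole range. In particular, a random partition of an even integer $N$ is graphical with probability $(c'+o(1))N^{-\theta/2}$, where $\theta\in[0.144,0.1875]$ is the persistence exponent of an explicit Gaussian process.
\end{abstract}

\section{Introduction}

A sequence of integers $n-1\ge d_1\ge\dots\ge d_n\ge0$ is \emph{graphic} if it lists the vertex degrees of a simple graph. How many graphic sequences of length $n$ are there?

Call this number $G(n)$, with $G(0)=1$. Improving on bounds of Burns~\cite{Burns}, Balister, Donderwinkel, Groenland, Johnston and Scott~\cite{BDGJS} proved that $G(n)=(c_{\rm deg}+o(1))4^n/n^{3/4}$. Bassan, Donderwinkel and Kolesnik~\cite{BDK} then expressed the constant through the numbers $\cT_n$ with which Walkup~\cite{Walkup} counted plane trees. With $\varphi$ denoting Euler's function, let
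\[
\cT_n=\frac1{2n}\sum_{d\mid n}\varphi(n/d)\binom{2d}d,\qquad \Omega(x)=\sum_{n\ge1}\cT_n\frac{x^n}n,\qquad \omega=\Omega(1/4).
\]
Their result is that $c_{\rm deg}=e^\omega/(4\Gamma(1/4))$. Neither paper gives a rate of convergence, and we know of no earlier formula for $G(n)$. Our first result provides one.

\begin{theorem}\label{thm:exact}
The generating function for graphic sequences is
\[
\sum_{n\ge0}G(n)x^n=\frac{e^{\Omega(x)}}4\left[(1-4x)^{-1/4}+(1-4x)^{1/4}+\Big(\frac{1+2x}{1-2x}\Big)^{1/4}+\Big(\frac{1-2x}{1+2x}\Big)^{1/4}\right].
\]
\end{theorem}

Let $H(n)$ count the sequences that satisfy the Erd\H os--Gallai inequalities but have odd sum. Computations in \cite[Section 5.2]{BDGJS} suggested that $G(n)-H(n)=\Theta(4^n/n^{5/2})$, which part (ii) below confirms.

\begin{cor}\label{cor:exp}
\textup{(i)} The ratio $G(n)/4^n$ has a complete asymptotic expansion in the powers $n^{-3/4-k/2}$ and $n^{-5/2-k}$, $k\ge0$. With $\omega'=\sum_{n\ge1}\cT_n4^{-n}$, it begins
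\[
G(n)=c_{\rm deg}\frac{4^n}{n^{3/4}}\left(1-\frac{\Gamma(1/4)}{4\Gamma(3/4)\sqrt n}+\frac{24\omega'-3}{32n}+O(n^{-3/2})\right).
\]
\textup{(ii)} We have $G(n)-H(n)\sim\dfrac{(3^{1/4}+3^{-1/4})e^\omega}{4\sqrt\pi}\cdot\dfrac{4^n}{n^{5/2}}$.

\noindent\textup{(iii)} The sequence $G(n)$ satisfies no linear recurrence with polynomial coefficients.
\end{cor}

\paragraph{Prescribing the number of edges.}
Our second result refines the theorem of \cite{BDGJS} to each number of edges. Let $P(n,m)$ be the number of sequences $n-1\ge d_1\ge\dots\ge d_n\ge0$ with sum $2m$, and let $G(n,m)$ of them be graphic. The former is a coefficient of a Gaussian binomial; see \cite{MPP} for asymptotics. By complementation we may assume $m\le\frac12\binom n2$. For $m\ge1$, define $\delta\ge0$, $\beta$ and $\kappa$ by
\begin{equation}\label{eq:par}
\sum_{j=1}^{n-1}\frac j{1+e^{\delta j}}=m,\qquad \beta=\delta n,\qquad \kappa=e^{-\beta}\sqrt m.
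\end{equation}
Let $V$ be the centred stationary Gaussian process with covariance $(1+|u|/2)e^{-|u|/2}$, and let
\[
\theta=-\lim_{u\to\infty}\tfrac1u\log\Prb(V\ge0\text{ on }[0,u])
\]
be its \emph{persistence exponent}. We will show that $1/(4\sqrt3)\le\theta\le3/16$.

\begin{theorem}\label{thm:edges}
Let $(n,m)$ run through pairs with $m\le\frac12\binom n2$, such that $m\to\infty$ and $\beta,\kappa$ converge in $[0,\infty]$. Then
\[
\frac{G(n,m)}{P(n,m)}=(c+o(1))\,(1+\kappa)^{\theta-1/4}\,m^{-\theta/2},
\]
where $c\in(0,\infty)$ depends only on the limits of $\beta$ and $\kappa$.
\end{theorem}

Passing to subsequences shows that the ratio is $\Theta((1+\kappa)^{\theta-1/4}m^{-\theta/2})$ uniformly over $1\le m\le\frac12\binom n2$. If the edge density tends to $p\in(0,1)$, then $\beta$ has a finite limit and the ratio is $(c_p+o(1))n^{-1/4}$. So the exponent found in \cite{BDGJS} holds at every positive density. The factor involving $\kappa$ disappears once $m$ falls below about $\pi^2n^2/(12\log^2n)$. For $n=2m+1$ we have $\beta\to\infty$ and $\kappa\to0$, and $P(n,m)$ counts all partitions of $2m$.

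\begin{cor}\label{cor:part}
There is a constant $c>0$ such that a uniformly random partition of an even integer $N$ is graphical with probability $(c+o(1))N^{-\theta/2}$. Here $0.072<\theta/2<0.094$.
\end{cor}

Wilf conjectured, and Pittel~\cite{Pittel} proved, that this probability tends to zero. The best previous bounds that we know of are a lower bound of order $N^{-1/2}$, due to Erd\H os and Richmond~\cite{ER}, and an upper bound $O(N^{-0.003})$, due to Melczer, Michelen and Mukherjee~\cite{MMM}.

\paragraph{Related work and methods.}
Both proofs start from the encoding by integrated walks in \cite{BDGJS}. For Theorem~\ref{thm:exact} we apply the Wiener--Hopf factorisation (see \cite{Spitzer}) to excursion areas, as Sina\u\i~\cite{Sinai} did. The series $\Omega$ enters through the count of zero-area bridges in \cite{BDK}, which we reprove as Lemma~\ref{lem:zero}. Similar exponential formulas are known for score sequences~\cite{CDFS} and for Sina\u\i\ excursions~\cite{DK}. What we add is that symmetry determines the rest of the factorisation, and that the parity and endpoint conditions can be imposed exactly.

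For Theorem~\ref{thm:edges} we tilt and condition in the manner of Fristedt~\cite{Fristedt}. The steps are then not identically distributed, so neither the exchangeability used in \cite{BDGJS} nor the results of Denisov and Wachtel~\cite{DW} apply. We compare the walk with two Gaussian semigroups, one scale at a time, using a strong and a weak norm in the spirit of \cite{KL}. A discrete form of the process $V$ already underlies the bound in \cite{MMM}.

\paragraph{Exact values.}
Theorem~\ref{thm:exact} yields $G(0),\dots,G(n)$ in $O(n^2)$ arithmetic operations. For example, its right-hand side begins
\[
\big(1+x+\tfrac32x^2+\tfrac52x^3+\tfrac{39}8x^4+\tfrac{83}8x^5+\tfrac{403}{16}x^6+\cdots\big)\big(1+\tfrac12x^2+x^3+\tfrac{35}8x^4+\tfrac{27}2x^5+\tfrac{829}{16}x^6+\cdots\big),
\]
which gives the known values $1,1,2,4,11,31,102$.

\paragraph{Paper overview.}
Section~\ref{sec:ref} recalls the encoding. Theorem~\ref{thm:exact} and Corollary~\ref{cor:exp} are proved in Section~\ref{sec:exact}. Section~\ref{sec:edges} derives Theorem~\ref{thm:edges} from several lemmas, whose proofs occupy Section~\ref{sec:tech}. Section~\ref{sec:end} records what remains open.

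\section{Reformulation and notation}\label{sec:ref}

A \emph{step} is a pair $(Z,Z')\in\{0,1\}^2$, and it moves a walk by $Z'-Z$. We index the steps of a walk of length $n$ by $j=n-1,\dots,0$, in that order, and set
\[
Y_t=\sum_{j\ge n-t}(Z_j'-Z_j),\qquad A_t=Y_1+\dots+Y_t,\qquad D=\sum_j j(Z_j+Z_j').
\]
The walk is a \emph{bridge} if $Y_n=0$, and its \emph{area} is then $A_n=A_{n-1}=\sum_j j(Z_j'-Z_j)\equiv D\pmod 2$. A bridge is \emph{good} if $A_t\ge0$ for all $t$. The next lemma is the reformulation of \cite[Section 2]{BDGJS}, with the degree sum recorded.

\begin{lemma}\label{lem:walk}
Sequences $n-1\ge d_1\ge\dots\ge d_n\ge0$ are in bijection with bridges of length $n$ having $Z_0=0$. Under this bijection $\sum_i d_i=D$, and the Erd\H os--Gallai inequalities hold if and only if the bridge is good. So graphic sequences correspond to good bridges with $Z_0=0$ and even area.
\end{lemma}

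\begin{proof}
Let $d'$ be the conjugate partition and let $\ell$ be the number of $i$ with $d_i\ge i$. For $i\le\ell$ put $a_i=d_i-i+1$ and $b_i=d_i'-i$. These are shifted Frobenius coordinates, so they range over all pairs of sets of equal size $\{a_i\}\subseteq\{1,\dots,n-1\}$ and $\{b_i\}\subseteq\{0,\dots,n-1\}$, and $\sum d_i=\sum(a_i+b_i)$. Let $Z$ and $Z'$ be the indicators of the two sets.

By the Erd\H os--Gallai theorem, in the form of \cite[Theorem 2.1]{BDGJS}, the sequence is graphic exactly when its sum is even and $\sum_{i\le k}b_i\ge\sum_{i\le k}a_i$ for all $k\le\ell$. For any decreasing integer sequence $(x_i)$,
\[
\sum_i(x_i-c)_+=\max_{k\ge0}\sum_{i\le k}(x_i-c),\qquad \sum_{i\le k}x_i=\min_{c\in\mathbb Z}\Big(kc+\sum_i(x_i-c)_+\Big).
\]
Hence the inequalities say that $\sum_i(b_i-c)_+-\sum_i(a_i-c)_+\ge0$ for all integers $c$. This difference equals $A_t$ when $c=n-t-1$, is constant for $c\le0$, and vanishes for $c\ge n-1$.
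\end{proof}

\section{Proof of the exact formula}\label{sec:exact}

An \emph{excursion} is a non-empty bridge that is at height $0$ only at its two ends; this includes the two flat steps. Let $\cB$, $\cG$ and $\cE$ be the generating functions of all bridges, good bridges and excursions, with $x$ marking length and $z$ marking area. Then $\cB=1/(1-\cE)$ and
\begin{equation}\label{eq:ct}
[x^n]\cB(x,z)=[u^0]\prod_{j=0}^{n-1}(1+uz^j)(1+u^{-1}z^{-j}).
\end{equation}
At $z=1$ this is $\binom{2n}n$. At $z=-1$ it is $\binom{2k}k$ for $n=2k$ and $2\binom{2k}k$ for $n=2k+1$. Therefore
\begin{equation}\label{eq:B}
\cB(x,1)=(1-4x)^{-1/2},\qquad \cB(x,-1)=\frac{1+2x}{\sqrt{1-4x^2}}=\Big(\frac{1+2x}{1-2x}\Big)^{1/2}.
\end{equation}

\subsection{Counting good bridges}

\begin{lemma}[after \cite{BDK}]\label{lem:zero}
We have $[z^0]\log\cB(x,z)=2\Omega(x)$.
\end{lemma}

\begin{proof}
Since $\log\cB=\sum_k\cE^k/k$, the coefficient of $x^nz^0$ is $\sum_b1/k(b)$. Here $b$ runs over the bridges of length $n$ and area $0$, and $k(b)$ is the number of excursions of $b$.

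Rotating the steps of a bridge cyclically, so that it starts from time $t$, changes its area by $-nY_t$. So every rotation of such a $b$ has area divisible by $n$. Conversely, a bridge of area $cn$ with $c\in\mathbb Z$ visits its mean height $c$, say at $k\ge1$ of the times $1,\dots,n$. Exactly these $k$ rotations have area $0$, and each has $k$ excursions. By double counting, $n\sum_b1/k(b)$ is the number of bridges of length $n$ with area divisible by $n$.

That number is the average of \eqref{eq:ct} over the $n$th roots of unity $z$. If $z$ has order $n/d$, then $\prod_j(1+uz^j)=(1-(-u)^{n/d})^d$, so \eqref{eq:ct} equals $\sum_i\binom di^2=\binom{2d}d$. The average is thus $2\cT_n$.
\end{proof}

\begin{lemma}\label{lem:good}
For $z=\pm1$ we have $\cG(x,z)=e^{\Omega(x)}\cB(x,z)^{1/2}$.
\end{lemma}

\begin{proof}
Among the times $t\ge0$ with $Y_t=0$, cut a bridge at the first one that minimises $A_t$. The area process is monotone along each excursion, so the second piece is an arbitrary good bridge. The first piece is an arbitrary bridge whose final area is strictly below the area at all its earlier zeros. Thus $\cB=\mathcal N\cG$, where $\mathcal N-1$ contains only negative powers of $z$ and $\cG$ only non-negative powers.

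It follows that $\log\cG$ consists of the terms of $\log\cB$ with non-negative powers of $z$. Since $\cB(x,z)=\cB(x,1/z)$, at $z=\pm1$ these terms sum to $\frac12\log\cB+\frac12[z^0]\log\cB$. Now apply Lemma~\ref{lem:zero}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
We must discard the good bridges with $Z_0=1$. Their last excursion is either positive or the flat step $(1,1)$. It has non-negative area, so what precedes it is an arbitrary good bridge.

Replacing every step $(Z,Z')$ by $(1-Z,1-Z')$ negates areas and exchanges these excursions with all the others. So at $z=\pm1$ their generating function is $\cE/2=(1-1/\cB)/2$. Lemmas~\ref{lem:walk} and~\ref{lem:good} now give, with $H(0)=0$,
\begin{equation}\label{eq:GH}
\sum_{n\ge0}\big(G(n)+zH(n)\big)x^n=\cG\cdot\Big(1-\frac\cE2\Big)=\frac{e^{\Omega}}2\big(\cB^{1/2}+\cB^{-1/2}\big)\qquad(z=\pm1).
\end{equation}
Average over the two values of $z$ and substitute \eqref{eq:B}.
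\end{proof}

\subsection{Asymptotic consequences}

\begin{proof}[Proof of Corollary~\ref{cor:exp}]
We have $\Omega(x)=\sum_{k\ge1}\varphi(k)k^{-2}\Lambda(x^k)$, where $\Lambda(x)=\sum_{d\ge1}\binom{2d}dx^d/(2d^2)$. Put $y=\sqrt{1-4x}$. Then $x\Lambda'(x)=\log\frac2{1+y}$, so $\Lambda$ is analytic off $[1/4,\infty)$ and
\[
\frac{d\Lambda}{dy}=-\frac{2y}{1-y^2}\log\frac2{1+y}=-2y\log2+2y^2+O(y^3).
\]
The difference $\Omega-\Lambda$ is analytic for $|x|<1/2$. Hence both series \eqref{eq:GH} are analytic in this disc slit along $[1/4,1/2)$. Near $x=1/4$ we have a convergent expansion
\[
e^{\Omega}=e^\omega\big(1-\omega'y^2+\tfrac23y^3+\cdots\big).
\]
The factor $\cB^{1/2}+\cB^{-1/2}$ equals $y^{-1/2}+y^{1/2}$ for $z=1$. For $z=-1$ it is analytic in $y^2$, with constant term $3^{1/4}+3^{-1/4}$. Parts (i) and (ii) follow by singularity analysis \cite[Chapter VI]{FS}, using
\[
[x^n]y^{2\alpha}=\frac{4^nn^{-\alpha-1}}{\Gamma(-\alpha)}\Big(1+\frac{\alpha(\alpha+1)}{2n}+\cdots\Big).
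\]

For (iii), let $p$ be an odd prime. The generating function continues analytically along the segment from $0$ to $x_p=4^{-1/p}e^{2\pi i/p}$. At $x_p$ the term $\Lambda(x^p)$ is bounded and has a branch point, while the rest of $\Omega$ is analytic. The bracket in Theorem~\ref{thm:exact} is analytic there, and is non-zero because its four terms have positive real part. So every $x_p$ is a singularity. A recurrence would give a linear differential equation with polynomial coefficients, and hence only finitely many singularities.
\end{proof}

\section{Prescribing the number of edges}\label{sec:edges}

From now on $(n,m)$ runs through a sequence as in Theorem~\ref{thm:edges}, with $\beta\to\beta_\infty$ and $\kappa\to\kappa_\infty$. We write $L=\sqrt m$. The positive constants $c,C$ do not depend on $(n,m)$, nor on the scales $S,S'$ introduced below.

\subsection{An inhomogeneous walk}

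From \eqref{eq:par} we get $n>2L$, $\delta L\le1$ and $\min\{n,1/\delta\}=\Theta(L)$. Viewing the sum there as a Riemann sum, we also find that $\delta L\to\gamma$ and $n/L\to\nu$ for some $\gamma\ge0$ and $\nu\in[2,\infty]$. If $\beta_\infty<\infty$ then $\nu<\infty$, and otherwise $\gamma=\pi/\sqrt{12}$.

For $1\le j\le n-1$, let $Z_j,Z_j'$ be independent Bernoulli variables with mean $p_j=1/(1+e^{\delta j})$. Then $\E D=2m$, and each outcome has probability proportional to $e^{-\delta D}$. Let
\[
E_t=\{A_1,\dots,A_t\ge0\},\qquad F=\{Y_{n-1}\in\{0,-1\},\ D=2m\}.
\]
On $E_t$ we say that the walk \emph{survives} to time $t$. On $F$ there is a unique last step with $Z_0=0$ that completes a bridge, so Lemma~\ref{lem:walk} gives
\begin{equation}\label{eq:ratio}
G(n,m)/P(n,m)=\Prb(E_{n-1}\cap F)/\Prb(F).
\end{equation}

The increments of $Y$ are symmetric, and the $t$th has variance $v_t=\frac12\cosh^{-2}(\delta(n-t)/2)$. We use $s_t=v_1+\dots+v_t$ as a clock. Since $v_t$ is non-decreasing and log-concave, $v_t/s_t$ is non-increasing. If $j/L\to u$, then
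\begin{equation}\label{eq:macro}
v_{n-j}\to v(u):=\tfrac12\cosh^{-2}(\gamma u/2),\qquad s_{n-j}/L\to\int_u^\nu v.
\end{equation}
Also $\log(v_{t+1}/v_t)=\int_{n-t-1}^{n-t}\delta\tanh(\delta u/2)\,du=\delta(1+O(v_t))$. Summing the increments $v_{t+1}-v_t$ gives
\begin{equation}\label{eq:v}
v_t=v_1+\delta s_{t-1}\big(1+O(\delta+v_t)\big),\qquad v_1=\Theta(\kappa/L),
\end{equation}
and $v_1/\delta\sim2\kappa/\gamma$ when $\beta_\infty=\infty$. Thus $v_t$ is nearly constant while $s_t\ll\kappa$, and nearly proportional to $s_t$ while $\kappa\ll s_t\ll L$. These two regimes will produce the exponents $\theta_0=1/4$ and $\theta_1=\theta$. Accordingly, put
\[
\Phi(S)=S^{-\theta_1}\min\{S,1+\kappa\}^{\theta_1-\theta_0},\quad \eps_0(S)=S^{-1/10}+\frac S\kappa,\quad \eps_1(S)=S^{-1/10}+\frac\kappa S+\frac SL.
\]
Theorem~\ref{thm:edges} asserts that \eqref{eq:ratio} is asymptotic to a positive multiple of $\Phi(L)$.

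For $0<S\le s_{n-1}$ let $t(S)$ be the first $t$ with $s_t\ge S$, and define the \emph{state}
\[
X_S=\big(S^{-1/2}Y_{t(S)},\ S^{-3/2}v_{t(S)}A_{t(S)}\big).
\]
Write $\mu_S(f)=\E[f(X_S);E_{t(S)}]$. We may also start the walk at time $t(S)$ in any state $x=(y,a)\in\R^2$, and we set
\[
T_{S,S'}f(x)=\E_x\big[f(X_{S'});\ A_t\ge0\text{ for }t(S)\le t\le t(S')\big].
\]
Surviving states lie in $\HH=\{a\ge0\}$. Let
\[
|x|=|y|+|a|/20,\qquad W(x)=e^{|x|},\qquad \|f\|=\sup|f|/W,\qquad \one=(1,1).
\]
We call $f$ \emph{increasing} if it is non-negative and non-decreasing in each coordinate. A \emph{block} is an interval $[S,S']\subseteq[4,s_{n-1}]$ with $4\le S'/S\le16$.

\subsection{Comparison with Brownian motion}

For $1\le r\le S'/S$, let $y_S(r)=S^{-1/2}Y_{t(rS)}$ and $w_S(r)=v_{t(S)}/v_{t(rS)}\in[1/(r+1),1]$. The $t$th step takes clock time $v_t$, so
\begin{equation}\label{eq:area}
S^{-3/2}v_{t(S)}A_{t(rS)}=a+\int_1^ry_S(u)w_S(u)\,du+O\big(S^{-1}\max|y_S|\big).
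\end{equation}
For the Gaussian analogue, let $B$ be a Brownian motion with $B_1=0$, and let $w$ be positive and continuous on $[1,\rho]$. Put $y(r)=y+B_r$ and $a(r)=a+\int_1^ry(u)w(u)\,du$, and define
\[
K^w_\rho f(y,a)=\E\left[f\Big(\frac{y(\rho)}{\rho^{1/2}},\frac{a(\rho)}{w(\rho)\rho^{3/2}}\Big);\ a(r)\ge0\text{ on }[1,\rho]\right].
\]
For $i\in\{0,1\}$ write $K^i_\rho$ for the case $w(r)=r^{-i}$. Brownian scaling gives $K^i_\rho K^i_{\rho'}=K^i_{\rho\rho'}$. All the operators $T$ and $K$ preserve increasing functions.

The following five lemmas are proved in Section~\ref{sec:tech}, independently of the rest of this section.

\begin{lemma}\label{lem:block}
Let $[S,S']$ be a block and let $\rho=S'/S$.
\begin{enumerate}
\item[(a)] For $p=1,2$ we have $T_{S,S'}W^p\le CW^{3p/4}$ and $K^i_\rho W^p\le CW^{3p/4}$, even with the survival condition removed.
\item[(b)] There is a coupling in which $\max_r|y_S(r)-y(r)|\le S^{-1/10}$ with probability $1-O(S^{-1/2})$.
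\item[(c)] For $i=0,1$ we have $\max_r|w_S(r)-r^{-i}|=O(\eps_i(S))$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:soft}
For $\rho>1$, the measure $K^w_\rho(x,\cdot)$ is absolutely continuous and depends weakly continuously on $x\in\HH$. Its density is positive on the interior of $\HH$ if $a>0$.

Suppose that $S\to\infty$, $S'/S\to\rho$, $w_S\to w$ uniformly, and the starting states converge within $\HH$. Then $y_S$, the final state and the indicator of survival converge jointly in distribution to their Gaussian analogues.
\end{lemma}

\begin{lemma}\label{lem:start}
We have $\mu_4(W)\le C$. If $S\to S_\infty\in(4,\infty)$, where $S_\infty$ avoids a certain countable set, then $\mu_S$ converges weakly.
\end{lemma}

\begin{lemma}\label{lem:spec}
The limit defining $\theta$ exists and lies in $[1/(4\sqrt3),3/16]$. For $i=0,1$ there are a probability measure $q_i$ on $\HH$, with almost everywhere positive density and $q_i(W)<\infty$, and a continuous function $0\le h_i\le CW^{3/4}$ on $\HH$, extended by zero, such that for $\rho\ge4$
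\[
q_iK^i_\rho=\rho^{-\theta_i}q_i,\qquad \|K^i_\rho W\|\le C\rho^{-\theta_i},
\]
and $\sup_{\|f\|\le1}\|\rho^{\theta_i}K^i_\rho f-q_i(f)h_i\|\to0$ as $\rho\to\infty$.
\end{lemma}

\begin{lemma}\label{lem:step}
Let $[S,S']$ be a block, let $f$ be increasing with $\|f\|\le1$, and put $\Delta=|T_{S,S'}f-K^i_{S'/S}f|$. Then $q_i(\Delta)\le C\eps_i(S)^{1/2}$. If $S\ge16$, then also $\|T_{S/4,S}\Delta\|\le C\eps_i(S)^{1/2}$.
\end{lemma}

\subsection{The order of the survival probability}

\begin{prop}\label{prop:order}
If $16\le4S\le S'\le s_{n-1}$, then $\|T_{S,S'}W\|\le C\Phi(S')/\Phi(S)$. Moreover,
\[
c\Phi(S')\le\mu_{S'}(1)\le\mu_{S'}(W)\le C\Phi(S').
\]
\end{prop}

\begin{proof}
Cut $[S,S']$ into blocks at $S'=S_0>\dots>S_J=S$. Let $f_k=T_{S_k,S'}1$, which is increasing, and let $b_k=f_k(\one)$.

Fix $R\ge1$. By Lemma~\ref{lem:block}(b), on a block with large enough left endpoint, the walk started from $\one$ has probability at least some $c_R>0$ of staying positive and ending above $R\one$. Hence $b_{k+1}\ge c_Rf_k(R\one)$. Using monotonicity for $|x|\le R/20$ and Lemma~\ref{lem:block}(a) for larger $|x|$, we also have
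\[
\|f_k\|\le\max\big\{f_k(R\one),\ Ce^{-R/80}\|f_{k-1}\|\big\}.
\]
Choose $R$ with $Ce^{-R/80}\le c_1$, and suppose for now that $S\ge S^*$, a large constant. Then
\[
\frac{\|f_k\|}{b_{k+1}}\le\max\Big\{\frac1{c_R},\frac{\|f_{k-1}\|}{b_k}\Big\},\qquad \frac{\|f_0\|}{b_1}\le\frac1{c_1},
\]
so $\|f_{k-1}\|\le Cb_k$ for all $k\ge1$. In the other direction, $b_k\le Cq_i(f_k)$, $q_i(f_k)\le C\|f_k\|$ and $\|f_k\|\le C\|f_{k-1}\|$. All these quantities therefore have the same order.

Lemmas~\ref{lem:spec} and~\ref{lem:step} now give
\[
\log\frac{q_i(f_k)}{q_i(f_{k-1})}=-\theta_i\log\frac{S_{k-1}}{S_k}+O\big(\eps_i(S_k)^{1/2}\big).
\]
This holds even when $\eps_i(S_k)$ is not small, since the left side is bounded. Sum over $k$, taking $i=0$ if $S_k\le\kappa$ and $i=1$ otherwise. The errors are dominated by geometric series and total $O(1)$, and switching $i$ costs a bounded factor. So $b_J$ and $\|f_J\|$ are both $\Theta(\Phi(S')/\Phi(S))$. The upper bound extends to $S<S^*$ by Lemma~\ref{lem:block}(a).

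On each block $TW\le\frac14W+C$, and $\Phi$ changes by a factor of at most $2$. Therefore
\[
\|T_{S,S'}W\|\le4^{-J}+C\sum_{k=1}^J4^{-k}\|T_{S,S_k}1\|\le C\Phi(S')/\Phi(S).
\]
Taking $S=4$ and using Lemma~\ref{lem:start} bounds $\mu_{S'}(W)$.

Finally, with probability at least $c$ the walk makes no down step by time $t(S^*)$ and at least $S^*/8$ up steps by time $t(S^*/2)$. It then survives and has $X_{S^*}\ge\one$. Together with the estimate for $b_J$, this gives the lower bound for $S'\ge4S^*$. For smaller $S'$ it suffices to make no down step.
\end{proof}

\subsection{Convergence of the surviving mass}

\begin{prop}\label{prop:conv}
If $S'\le s_{n-1}$ and $S'/L$ has a positive limit, then $\mu_{S'}/\Phi(L)$ converges weakly to a finite measure whose density is positive almost everywhere on $\HH$.
\end{prop}

\begin{proof}
By Proposition~\ref{prop:order} these measures are tight, with mass $\Theta(1)$. For convergence it is therefore enough to test against a bounded continuous increasing function $g$.

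Fix a large $R$. We use the \emph{window} $I_0=[R,\kappa/R]$ if $\kappa_\infty=\infty$, and the window $I_1=[R(1+\kappa),L/R]$ if $\beta_\infty=\infty$. At least one is present, and in each the ratio of the endpoints tends to infinity. Cut the windows into blocks, and write $\mu_{S'}(g)$ as a product of operators by the Markov property. Working from the last block to the first, replace the operator of each block in $I_i$ by the corresponding $K^i_\rho$.

When the block starting at $S$ is replaced, it acts on an increasing function $f$. This function is obtained from $g$ by at most four runs of operators, each of a single type. So Lemma~\ref{lem:spec} and Proposition~\ref{prop:order} give $\|f\|\le C\Phi(L)/\Phi(S)$, with $C$ independent of $R$. By Lemma~\ref{lem:step}, the replacement changes the product by at most
\[
C\mu_{S/4}(W)\,\eps_i(S)^{1/2}\|f\|\le C\eps_i(S)^{1/2}\Phi(L).
\]
The total change is $O(R^{-1/20})\Phi(L)$. It thus suffices to show, for arbitrarily large fixed $R$, that the modified product divided by $\Phi(L)$ converges.

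Suppose both windows are present, and put $\rho_0=\kappa/R^2$ and $\rho_1=L/(R^2(1+\kappa))$. By Lemma~\ref{lem:spec}, the modified product is
\[
\rho_0^{-\theta_0}\rho_1^{-\theta_1}\Big(\mu_R(h_0)\;q_0\big(T_{\kappa/R,\,R(1+\kappa)}h_1\big)\;q_1\big(T_{L/R,\,S'}g\big)+o(1)\Big).
\]
The prefactor is asymptotic to $R^{2\theta_0+2\theta_1}\Phi(L)$. The first factor in the bracket converges by Lemma~\ref{lem:start}, for all but countably many $R$. The other two converge by Lemma~\ref{lem:soft}, as the weights $w_S$ converge by \eqref{eq:v} and \eqref{eq:macro} respectively. Uniform integrability follows from $h_i\le CW^{3/4}$ and Proposition~\ref{prop:order}.

With one window the argument is the same, with two factors. They are $\mu_R(h_0)\,q_0(T_{\kappa/R,S'}g)$ if $\beta_\infty<\infty$, and $\mu_{R(1+\kappa)}(h_1)\,q_1(T_{L/R,S'}g)$ if $\kappa_\infty<\infty$.

By Lemma~\ref{lem:soft}, the limit at $S'$ is the image of the limit at $S'/4$ under some $K^w_4$. So every such limit is absolutely continuous. In particular the non-zero limit at $S'/4$ charges $\{a>0\}$, and hence its image has positive density.
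\end{proof}

\subsection{Proof of Theorem~\ref{thm:edges}}

To impose the event $F$ we use a local limit theorem, also proved in Section~\ref{sec:tech}.

\begin{lemma}\label{lem:llt}
Fix $0\le u_1<u_2\le1$, and let sums run over $u_1L<j\le u_2L$. Uniformly in integers $k,l$,
\[
L^2\,\Prb\Big(\sum(Z_j'-Z_j)=k,\ \sum j(Z_j+Z_j')=l\Big)=\psi\Big(\frac k{L^{1/2}},\frac{l-2\sum jp_j}{L^{3/2}}\Big)+o(1),
\]
where $\psi$ is a non-degenerate Gaussian density. If $\sum j(Z_j'-Z_j)$ is prescribed as well, the probability is $O(L^{-7/2})$.
\end{lemma}

For fixed $\eta\in(0,1]$, let $t_\eta=n-1-\lfloor\eta L\rfloor$ and $U_\eta=L^{-3/2}\sum_{j>\eta L}j(Z_j+Z_j'-2p_j)$. Given the first $t_\eta$ steps, Lemma~\ref{lem:llt} shows that $F$ has probability
\begin{equation}\label{eq:F}
L^{-2}\big(2\psi_\eta(L^{-1/2}Y_{t_\eta},U_\eta)+o(1)\big),
\end{equation}
uniformly, for a Gaussian density $\psi_\eta$. We have $\sum_jj^kv_{n-j}=O(L^{k+1})$ for each fixed $k$, so the central limit theorem applies to $(L^{-1/2}Y_{t_\eta},U_\eta)$. Hence $L^2\Prb(F)$ has a finite positive limit. We now prove the same for $L^2\Prb(E_{n-1}\cap F)/\Phi(L)$.

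\paragraph{Step 1: The degree sum decouples from survival.}
Split $U_\eta=U'+U''$ into the contributions of the steps up to and after time $t(L/R)$, with $R$ large. By H\"older's inequality, the steps up to $t(S)$ contribute variance at most
\[
L^{-3}s_{t(S)}^{3/4}\Big(\sum_jj^8v_{n-j}\Big)^{1/4}\le C(S/L)^{3/4}.
\]
The steps between $t(S/4)$ and $t(S)$ are independent of $E_{t(S/4)}$, and $\Phi(S)\le(L/S)^{1/4}\Phi(L)$. Summing over $S=4^{-k}L/R$ until $S$ is bounded, Proposition~\ref{prop:order} gives
\[
\E[|U'|;E_{t_\eta}]\le C\sum_S\Phi(S)(S/L)^{3/8}\le CR^{-1/8}\Phi(L).
\]
Next, $Z_j'-Z_j$ and $Z_j+Z_j'$ are uncorrelated. By Donsker's theorem, $U''$ and the rescaled increments of $Y$ after time $t(L/R)$ converge jointly to a normal variable and an independent Brownian motion.

Apply Proposition~\ref{prop:conv} at $L/R$, then Lemma~\ref{lem:soft}, and let $R\to\infty$. We find that under $\Prb(\,\cdot\cap E_{t_\eta})/\Phi(L)$, the law of
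\[
(L^{-1/2}Y_{t_\eta},\ L^{-3/2}A_{t_\eta},\ U_\eta)
\]
converges weakly to the product of a finite measure with positive density on $\HH$ and a non-degenerate normal law. By \eqref{eq:F}, $L^2\Prb(E_{t_\eta}\cap F)/\Phi(L)$ converges.

\paragraph{Step 2: The last steps rarely matter.}
Let $\eta\le1/2$ and $Y^*=\max_{t\ge t_\eta}|Y_{n-1}-Y_t|$, so that $\E Y^*\le C\sqrt{\eta L}$. On $(E_{t_\eta}\cap F)\setminus E_{n-1}$ the area changes sign after time $t_\eta$, which forces $|A_{n-1}|\le\eta L(1+Y^*)$.

Condition on all steps except those with $L/2<j\le L$. This determines $Y^*$ and the event $E_{t_1}$, which has probability $O(\Phi(L))$. Summing the last bound of Lemma~\ref{lem:llt} over the permitted values of $A_{n-1}$ gives
\[
\Prb\big((E_{t_\eta}\cap F)\setminus E_{n-1}\big)\le C\Phi(L)L^{-7/2}\big(1+\eta L(1+\E Y^*)\big)\le\big(C\eta^{3/2}+o(1)\big)\frac{\Phi(L)}{L^2},
\]
with $C$ independent of $\eta$. Letting $\eta\to0$ shows that $L^2\Prb(E_{n-1}\cap F)/\Phi(L)$ has a finite limit.

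\paragraph{Step 3: The limit is positive.}
Take $\eta=1/2$ and a large constant $Q$. By Step 1, with probability at least $c_Q\Phi(L)$ the event $E_{t_\eta}$ holds, $|Y_{t_\eta}|\le\sqrt L$, $|U_\eta|\le1$ and $A_{t_\eta}\ge QL^{3/2}$. Given such a history, $F$ has probability at least $cL^{-2}$ by \eqref{eq:F}, with $c$ independent of $Q$.

For the area to become negative, $Y$ must move by at least $Q\sqrt L/2$ within one half of the remaining steps. Apply Kolmogorov's inequality to that half and Lemma~\ref{lem:llt} to the other. The probability that this happens together with $F$ is $O(Q^{-2}L^{-2})$, which is below $cL^{-2}/2$ for large $Q$.

By \eqref{eq:ratio}, $G(n,m)/(P(n,m)\Phi(L))$ therefore has a finite positive limit. Two sequences with the same $(\beta_\infty,\kappa_\infty)$ can be interleaved, so the limit depends only on this pair. \qed

\section{Proofs of the technical lemmas}\label{sec:tech}

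\subsection{Estimates for the walk}

\begin{proof}[Proof of Lemma~\ref{lem:block}]
(a) Let $t=t(S)$ and $t'=t(S')$. Then $X_{S'}=MX_S+\zeta$, where $\zeta$ depends only on the new steps and
\[
M(y,a)=\Big(\rho^{-1/2}y,\ \frac{v_{t'}}{v_t}\rho^{-3/2}\Big(a+\frac{v_t(t'-t)}Sy\Big)\Big).
\]
We have $v_{t'}/v_t\le s_{t'}/s_t\le\frac{33}{32}\rho$ and $v_t(t'-t)\le s_{t'}-s_t\le S'$. So the diagonal entries of $M$ are at most $1/2$ and $33/64$, and the off-diagonal entry is at most $33/8$. This gives $|Mx|\le\frac34|x|$.

Similarly $|\zeta|\le CS^{-1/2}\max_{t\le k\le t'}|Y_k-Y_t|$. The $k$th increment $\xi_k$ satisfies $\E e^{\lambda\xi_k}\le e^{v_k(\cosh\lambda-1)}$, so L\'evy's inequality gives $\E e^{2|\zeta|}\le C$. This proves the bound for $T$, and the Gaussian case is the same.

(b) Embed the unscaled walk in a Brownian motion as follows. For step $k$, with probability $v_k$ wait until the motion has moved by $1$, and otherwise do not wait. The waiting times are independent, with mean $v_k$ and variance $O(v_k)$. By Kolmogorov's inequality their partial sums stay within $S^{3/4}$ of their means with probability $1-O(S^{-1/2})$. With at least this probability, the motion varies by at most $S^{2/5}$ on every subinterval of $[0,20S]$ of length $2S^{3/4}$. Now rescale.

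(c) We may assume that $\eps_i(S)$ is small. For $i=0$, \eqref{eq:v} and $\delta L\le1$ give $v_k=v_1(1+O(s_k/\kappa))$. For $i=1$, the quantity $e^{-\beta}=\kappa/L\le\eps_1(S)^2$ is small, so $\delta=\Theta(1/L)$. Then \eqref{eq:v} gives $v_k=\delta s_k(1+O(\eps_1(S)))$ on the block. In both cases the claim follows, since $s_{t(rS)}=rS+O(1)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:soft}]
The pair $(y(\rho),a(\rho))$ is a non-degenerate Gaussian vector. Given its value, the support of $y(\cdot)$ consists of all continuous paths from $y$ that are compatible with that value. If $a>0$ and $a(\rho)>0$, some such path has $a(\cdot)>0$ throughout: choose a positive $C^1$ function $a(\cdot)$ with the required values and derivatives at both ends. This proves the assertions about densities.

For $r_0>1$, the minimum of $a(\cdot)$ on $[r_0,\rho]$ has no atoms. Indeed, write $B_r=(r-1)N+\tilde B_r$, with $N$ normal and $\tilde B$ an independent Brownian bridge; the minimum is strictly increasing in $N$. If $a=0$ and $y\le0$, the area becomes negative at once, by Blumenthal's zero-one law.

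So almost surely one of two things happens. Either $a(\cdot)$ is negative somewhere, or it is positive on $(1,\rho]$ and at least one of $a,y$ is positive. In both cases the survival status is unchanged by small uniform perturbations of the path and weight, and by small moves of the starting point within $\HH$. (If $a=0<y$, the perturbed area increases on a fixed initial interval.) The remaining assertions follow from \eqref{eq:area} and Donsker's theorem for triangular arrays.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:start}]
Let $t=t(4)$. For $k\le t$ we have $s_{k-1}/s_k=1-v_k/s_k\le e^{-v_t/s_t}$, and so $(t-k)v_t\le s_t\log(s_t/s_k)$. Since $A_t=\sum_k(t-k+1)\xi_k$, the variable $W(X_4)$ is at most a sum of four terms $\exp(\sum_k\lambda_k\xi_k)$ with $|\lambda_k|\le1+\frac12\log(s_t/s_k)$. Each has expectation at most
\[
\exp\Big(e\sum_{k\le t}v_k(s_t/s_k)^{1/2}\Big)\le\exp(2es_t)\le C.
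\]

If $\beta_\infty<\infty$, then for each fixed $k$ we have $v_k\to v(\nu)>0$. Provided that $S_\infty$ is not a multiple of $v(\nu)$, the time $t(S)$ is eventually constant, and $\mu_S$ converges.

If $\beta_\infty=\infty$, then $v_{t(S)}\to0$ by \eqref{eq:v}. In the clock $s_t$, the walk therefore converges to a rate-one continuous-time simple random walk $\hat Y$. Let $\sigma=\lim v_1/\delta=2\kappa_\infty/\gamma$. By \eqref{eq:v},
\[
v_{t(S)}/v_{t(s)}\to\hat w(s):=(\sigma+S_\infty)/(\sigma+s)
\]
locally uniformly in $s>0$, where $\hat w=1$ if $\sigma=\infty$. As $\hat Y$ vanishes near $0$, the process $v_{t(S)}A_{t(s)}$ converges jointly with the walk to $\int_0^s\hat Y\hat w$.

If there is no jump, both walks survive in state $(0,0)$. Otherwise survival is decided by the signs of the integral at $S_\infty$ and at the jump times after the first. These values are strictly monotone in the first jump time, and so are almost surely non-zero. Hence $\mu_S$ converges.
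\end{proof}

\subsection{The Gaussian semigroups}

\begin{proof}[Proof of Lemma~\ref{lem:spec}]
Fix $i$ and drop it from the notation. With the survival condition removed, $K_\rho$ is the transition operator of
\[
\Big(r^{-1/2}B_r,\ r^{i-3/2}\int_0^rB_uu^{-i}\,du\Big),
\]
where now $B_0=0$. This process is stationary in $\log r$; let $\pi$ be its marginal law. Its values at $r=1$ and $r=4$ form a non-degenerate Gaussian vector, so their canonical correlations $r_1,r_2$ are below $1$. Their joint density with respect to $\pi\otimes\pi$ then has finite squared $L^2$ norm $\prod_k(1-r_k^2)^{-1}$. Hence $K_4$ is Hilbert--Schmidt on $L^2(\HH,\pi)$. Its kernel is almost everywhere positive by Lemma~\ref{lem:soft}.

Jentzsch's theorem \cite[Theorem V.6.6]{Schaefer} states that the spectral radius of such an operator is a positive, algebraically simple eigenvalue, with an almost everywhere positive eigenfunction $h$, and that all other eigenvalues have smaller modulus. Applied to the adjoint, it gives the density of $q$, which lies in $L^2(\pi)$. So $q(W)<\infty$. Normalise so that $q(1)=q(h)=1$.

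The contractions $K_\rho$ commute with $K_4$, so they share $h$ and $q$. The eigenvalue is multiplicative and monotone in $\rho$, so it equals $\rho^{-\alpha}$ for some $\alpha\ge0$. The spectral gap gives $\rho^\alpha K_\rho f\to q(f)h$ in $L^2(\pi)$, uniformly over $\|f\|\le1$. The measure $K_4(x,\cdot)$ is dominated by a Gaussian law with smaller covariance than $\pi$, so its density lies in $L^2(\pi)$, with norm locally bounded in $x$. Applying $K_4$ once more therefore makes the convergence locally uniform. Taking $f=1$ and using Lemma~\ref{lem:soft} shows that $h$ is continuous on $\HH$.

By Lemma~\ref{lem:block}(a),
\begin{equation}\label{eq:tail}
K_{4\rho}W\le C\|K_\rho W\|\,W^{3/4}.
\end{equation}
Use this outside a large compact set and the locally uniform bound inside it. We get
\[
(4\rho)^\alpha\|K_{4\rho}W\|\le\max\{\rho^\alpha\|K_\rho W\|,\,C\},
\]
and so $\|K_\rho W\|\le C\rho^{-\alpha}$. Then \eqref{eq:tail} gives $h\le CW^{3/4}$ and upgrades the convergence to the norm $\|\cdot\|$.

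Since $\pi(K_\rho1)\sim\pi(h)\rho^{-\alpha}$, the number $\alpha$ is the persistence exponent of the second coordinate of the stationary process. At lag $u\ge0$ in $\log r$, its correlation for $i=0$ and $i=1$ is
\[
C_0(u)=\tfrac32e^{-u/2}-\tfrac12e^{-3u/2}\qquad\text{and}\qquad C_1(u)=(1+u/2)e^{-u/2}
\]
respectively. For $i=1$ this gives $\alpha=\theta$. For $i=0$, Sina\u\i~\cite{Sinai} proved that $1+\int_0^rB$ stays non-negative up to time $\rho$ with probability $\Theta(\rho^{-1/4})$. This probability is $K_{\rho+1}1(0,1)$, and $h(0,1)>0$ by Lemma~\ref{lem:soft}, so $\alpha=1/4$.

It remains to bound $\theta$. By Slepian's inequality, a larger correlation gives a smaller exponent. The correlation $1/\cosh(u/2)$ has exponent $3/16$, by Poplavskyi and Schehr~\cite{PS} and FitzGerald, Tribe and Zaboronski~\cite{FTZ}. The inequality $C_1(u)\ge1/\cosh(u/2)$ is equivalent to $\tanh(u/2)\le u/2$, so $\theta\le3/16$.

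For the lower bound we show that $C_0(u/\sqrt3)\ge C_1(u)$. Both sides decrease from $1$ to $0$. With $z=u/(2\sqrt3)$, the ratio of their derivatives is $e^{(\sqrt3-2)z}\sinh(z)/z$. This function is log-convex, starts at $1$ with negative slope, and tends to infinity, so it crosses $1$ exactly once. Thus $C_0(u/\sqrt3)-C_1(u)$ increases from $0$ and then decreases to $0$. Hence $\theta\ge1/(4\sqrt3)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:step}]
Write $T=T_{S,S'}$, $\eps=\eps_i(S)$ and $\eta=\eps^{1/2}$. By Lemma~\ref{lem:block}(a) we may assume that $\eps$ is small. Let $g=K^i_{S'/S}f$, which is increasing. We claim that
\begin{equation}\label{eq:sand}
g(x-\eta\one)-C\eta W(x)\le Tf(x)\le g(x+\eta\one)+C\eta W(x).
\end{equation}
For $|x|>\eps^{-1/4}$ this holds because $Tf,g\le CW^{3/4}$. Otherwise use the coupling of Lemma~\ref{lem:block}(b). Outside an event of probability $O(\eps)$, it succeeds and $\max|B|\le\eps^{-1/4}$. By \eqref{eq:area} and Lemma~\ref{lem:block}(c), the discrete and Gaussian positions, areas and final states then differ by $O(\eps^{3/4})$, which is much smaller than $\eta$. So the discrete ones lie between the Gaussian ones started from $x-\eta\one$ and $x+\eta\one$. The exceptional event contributes at most $C\eta W(x)$, by Cauchy--Schwarz and Lemma~\ref{lem:block}(a). This proves \eqref{eq:sand}.

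Thus $\Delta\le g_\eta+C\eta W$, where $g_\eta(x)=g(x+\eta\one)-g(x-\eta\one)\ge0$. Let $\Xi$ be the final state in the definition of $K^i_4$, started from $x$, with no survival condition. It has a fixed non-degenerate covariance. Shifting its density by $O(\eta)$ therefore changes that density by $O(\eta W(x))$ in the $W$-weighted $L^1$ norm. Hence
\[
\E\,g_{2\eta}(\Xi)\le C\eta W(x).
\]
In particular $q_i(g_\eta)=4^{\theta_i}q_i(K^i_4g_\eta)\le C\eta$, which gives the first assertion.

For the second, note that $\eps_i(S/4)\le4\eps$. The same coupling argument on the block $[S/4,S]$ gives $T_{S/4,S}\,g_\eta(x)\le\E\,g_{2\eta}(\Xi)+C\eta W(x)\le C\eta W(x)$.
\end{proof}

\subsection{The local limit theorem}

\begin{proof}[Proof of Lemma~\ref{lem:llt}]
Let $J$ be the range of summation, and let $\langle\cdot\rangle$ denote distance to the nearest integer. For real $u,u'$ we claim that
\[
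\sum_{j\in J}\langle u+ju'\rangle^2\ge cL\min\{1,\langle u\rangle^2+L^2\langle u'\rangle^2\}.
\]
If $\langle u\rangle\ge2L\langle u'\rangle$, every term is at least $\langle u\rangle^2/4$. Otherwise choose $k\le|J|/2$ with $\langle ku'\rangle\ge c\min\{1,L\langle u'\rangle\}$, and use $\langle u+ju'\rangle+\langle u+(j+k)u'\rangle\ge\langle ku'\rangle$.

Since $c\le p_j\le1/2$ on $J$, the characteristic function of $(\sum Z_j',\sum jZ_j')$ at $2\pi(u,u')$ has modulus at most $\exp(-cL\min\{1,\langle u\rangle^2+L^2\langle u'\rangle^2\})$. The same bound holds for $(\sum(Z_j'-Z_j),\sum j(Z_j+Z_j'))$, by independence. The first assertion follows from the central limit theorem, Fourier inversion and dominated convergence.

Fourier inversion also shows that $(\sum Z_j',\sum jZ_j')$ has point probabilities $O(L^{-2})$, and that $\sum jZ_j$ has point probabilities $O(L^{-3/2})$. Prescribing all three sums determines $\sum jZ_j$ and, given the $Z_j$, also $(\sum Z_j',\sum jZ_j')$. This gives the bound $O(L^{-7/2})$.
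\end{proof}

\section{Concluding remarks}\label{sec:end}

\paragraph{The exponent $\theta$.}
We have characterised $\theta$ and bounded it, but we have no closed form for it. The constants in Theorem~\ref{thm:edges} and Corollary~\ref{cor:part} are likewise obtained only as limits.

\paragraph{An exact formula with edges.}
Exchanging two excursions preserves the length and area of a bridge, but in general changes $D$. The factorisation in Lemma~\ref{lem:good} therefore does not record the number of edges. Whether $G(n,m)$ has an explicit generating function remains open.

\end{document}
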